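# The poles of the complete twisted exterior and symmetric square $L$-functions of $GL(n)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\pi$ be a cuspidal automorphic representation of $GL(n)$ over a number field and $\chi$ a Hecke character. We determine all poles of the complete $L$-functions $\Lambda(s,\pi,\wedge^2\otimes\chi)$ and $\Lambda(s,\pi,\mathrm{Sym}^2\otimes\chi)$, with every ramified and archimedean factor included. The proof is unconditional and does not use the trace formula. In the essentially self-dual case we show that a pole in $(0,1)$ must have positive residue, which is incompatible with the functional equation.

## 1. Introduction

Let $F$ be a number field and $n\ge2$. Let $\pi$ be a unitary cuspidal automorphic representation of $GL_n(\mathbb A_F)$, and let $\chi$ be a unitary Hecke character. Write $\phi_v$ for the Langlands parameter of $\pi_v$. For $r\in\{\wedge^2,\mathrm{Sym}^2\}$ put
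$$\Lambda(s,\pi,r\otimes\chi)=\prod_{\text{all }v}L\big(s,r(\phi_v)\otimes\chi_v\big).$$
This function is meromorphic and satisfies
$$\Lambda(s,\pi,r\otimes\chi)=\varepsilon_r\,q_r^{1/2-s}\,\Lambda(1-s,\pi^\vee,r\otimes\chi^{-1})\tag{1.1}$$
with $q_r>0$ and $\varepsilon_r\in\mathbb C^\times$. This follows from [Sh90, Theorem 7.7] and the equality of Shahidi's local $L$-factors with the ones above [Sh85, He, She].

**Theorem 1.1.**

1. *If $\pi^\vee\not\cong\pi\otimes\chi|\cdot|^{it}$ for every real $t$, then $\Lambda(s,\pi,\wedge^2\otimes\chi)$ and $\Lambda(s,\pi,\mathrm{Sym}^2\otimes\chi)$ are entire.*
2. *If $\pi^\vee\cong\pi\otimes\chi|\cdot|^{it}$ with $t$ real, then exactly one of them is entire. The other has simple poles at $s=it$ and $s=1+it$, and no other poles.*
3. *If $\pi^\vee\cong\pi\otimes\chi$, then $\varepsilon_{\wedge^2}=\varepsilon_{\mathrm{Sym}^2}=1$.*

Reciprocals of local factors are entire, so we obtain the following.

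**Corollary 1.2.** *For every finite set $S$ of places, the partial $L$-function $L^S(s,\pi,r\otimes\chi)$ is entire in case 1. In case 2 it is holomorphic apart from at most simple poles at $it$ and $1+it$.*

### Previous results

Miller and Schmid [MS] proved Corollary 1.2 for $F=\mathbb Q$, $r=\wedge^2$, $\chi$ a Dirichlet character, and $S$ containing all ramified primes. For general $n$, the best other results known to me are these.

* Kim [Ki] proved that the complete untwisted functions are entire when $\pi$ is not self-dual up to a twist by $|\cdot|^{it}$, and that the exterior square is entire for odd $n$. Part 1 follows his method, and I claim no novelty for it.
* Belt [Be] for $\wedge^2$, and Takeda [Ta] for $\mathrm{Sym}^2$, treated all $F$ and $\chi$. Their results concern partial $L$-functions, with the archimedean and ramified factors removed.
* Grbac [Gr] treated both complete functions for $\chi=1$, using Arthur's endoscopic classification. That classification is conditional on the twisted weighted fundamental lemma; see [AGIKMS].
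* Jo and Yadav [JY, Corollary 7.4.3] recently treated the complete *untwisted exterior* square over any number field, unconditionally. They build on the local theory of Jacquet–Shalika integrals, in particular [JLST].

### What is new

The main new result is part 2, for the complete $L$-functions, in two cases:

* **the symmetric square with an arbitrary twist**, where an unconditional proof is new even for $\chi=1$;
* **the exterior square with an arbitrary twist.** Replacing $\pi$ by $\pi\otimes\eta$ changes $\chi$ only by $\eta^2$, so this does not reduce to the untwisted case.

Part 3 extends a theorem of Lapid [La] from $\chi=1$ to all $\chi$. We also determine the poles in $\operatorname{Re}s\ge0$ of the cuspidal Siegel Eisenstein series on split $GSpin$ groups (Corollary 4.3).

### The method

Suppose $\pi^\vee\cong\pi\otimes\chi$, and suppose $\Lambda$ has a pole at $s_0\in(0,1)$. By (1.1) it also has a pole at $1-s_0$. If $\varepsilon_r=1$, the two residues have opposite signs. On the other hand, both poles give residual Eisenstein series, and the residue of the global intertwining operator is positive semidefinite at each. This is a contradiction, provided that no normalized local intertwining operator can be positive semidefinite at one point and negative semidefinite at the other.

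The local statement is the main difficulty. Without the Ramanujan conjecture, the local operators may degenerate several times between the two points. We prove it in Theorem 2.2, for any split reductive group.

The use of positivity, together with a comparison with the operator at $s=0$, is due to Lapid and Rallis [LR, La], who applied it at the known pole $s=1$. The local argument uses Vogan's signature characters [Vo84], in the $p$-adic form of Barbasch–Moy [BM] and Ciubotaru [Ci]. Lemma 2.5 is a variant of results on compact traces in [Da, Ci].

## 2. A local sign theorem

Let $k$ be a local field of characteristic zero and $G$ a split connected reductive group over $k$. Fix a split maximal torus $T$ and a maximal compact subgroup $K$ in good position. Representations are admissible of finite length. For archimedean $k$ we work with Harish-Chandra modules.

Parabolic subgroups $Q$ contain $T$. We write $M_Q\supset T$ for the Levi factor, $\bar Q$ for the opposite parabolic, $i_Q$ for normalized induction, and $J_{Q'|Q}$ for the standard intertwining operators. Put $\mathfrak a_Q^*=X^*(M_Q)\otimes\mathbb R$. For $\lambda\in\mathfrak a_Q^*\otimes\mathbb C$, let $\tau_\lambda$ be the corresponding unramified twist of $\tau$. Restriction to $K$ realizes $i_Q(\tau_\lambda)$ on a space independent of $\lambda$.

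Fix a Weyl-invariant Euclidean norm on $X^*(T)\otimes\mathbb R$. We use the same norm for all Levi subgroups.

### 2.1. A grading of the Grothendieck group

A *standard module* is a representation $i_Q(\tau_\lambda)$ with $\tau$ irreducible, unitary and tempered, and $\lambda\in\mathfrak a_Q^*$ strictly dominant. We use the Langlands classification in the following form [BW, IV.4 and XI.2].

* The operator $J_{\bar Q|Q}(\tau_\lambda)$ is given by a convergent integral. Its kernel is the unique maximal proper submodule, and its image is the Langlands quotient.
* Each irreducible representation is the Langlands quotient for a triple $(Q,\tau,\lambda)$, unique up to conjugacy.
* Every constituent of the kernel has Langlands exponent $\lambda'$ with $\|\lambda'\|<\|\lambda\|$.

For an irreducible representation $\rho$ of a Levi subgroup, define $b(\rho)$ as follows.

* If $k$ is $p$-adic, write the cuspidal support as $\kappa_\mu$ with $\kappa$ unitary and $\mu$ real, and put $b(\rho)=\|\mu\|^2$.
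* If $k=\mathbb R$ and the infinitesimal character is $\mu$, put $b(\rho)=\|\operatorname{Re}\mu\|^2$.
* If $k=\mathbb C$ and the infinitesimal character is $(\mu_1,\mu_2)$, put $b(\rho)=\frac12(\|\operatorname{Re}\mu_1\|^2+\|\operatorname{Re}\mu_2\|^2)$.

Let $\tau$ be an irreducible representation of $M_Q$ with unitary central character. Then its parameter $\operatorname{Re}\mu$, or $\operatorname{Re}(\mu_1+\mu_2)$, is orthogonal to $\mathfrak a_Q^*$. Hence every constituent $\rho$ of $i_Q(\tau_\lambda)$ satisfies
$$b(\rho)=b(\tau)+\|\operatorname{Re}\lambda\|^2.\tag{2.1}$$

Define the *degree* of a standard module $i_Q(\tau_\lambda)$, and of its Langlands quotient, to be $b(\tau)$. By (2.1), all other constituents of the standard module have strictly larger degree.

There are only finitely many irreducibles with a given cuspidal support or infinitesimal character. So the standard modules form a basis of the real Grothendieck group $R(G)$, related unitriangularly to the basis of irreducibles. Let $R_c$ be the span of the standard modules of degree $c$. Let $p_c$ be the projection of $R(G)=\bigoplus_c R_c$ onto $R_c$, and define $R_{\ge c}$ and $R_{>c}$ in the obvious way.

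**Lemma 2.1.**

1. *$R_{>c}$ is spanned by the irreducibles of degree $>c$. If $\rho$ is irreducible of degree $c$, then $p_c[\rho]$ is the class of its standard module.*
2. *Unramified twisting and parabolic induction preserve the grading.*

*Proof.* Part 1 follows from unitriangularity. An unramified twist of a standard module is a standard module of the same degree.

For induction, it suffices to show that $[i_Q(\tau_\lambda)]\in R_{b(\tau)}$ for $\tau$ irreducible tempered and $\lambda$ real. This class does not depend on the choice of $Q$ with given Levi factor, so we may assume that $\lambda$ is weakly dominant. Induce first to the Levi subgroup whose roots are those orthogonal to $\lambda$. There $\tau$ induces to a direct sum of irreducible tempered representations $\tau_j$, and $b(\tau_j)=b(\tau)$ by (2.1). Thus $i_Q(\tau_\lambda)$ is a direct sum of standard modules of degree $b(\tau)$. ∎

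### 2.2. The theorem

Let $\delta$ be a unitary discrete series representation of $M_Q$, and put $c=b(\delta)$. Fix $\nu,\lambda\in\mathfrak a_Q^*$, and realize
$$I_t=i_Q(\delta_{\nu+t\lambda})\qquad(0\le t\le1)$$
on a fixed space $V$. A family of forms $B_t$ on $V$ is *analytic* if each function $t\mapsto B_t(f,f')$ is real analytic on $[0,1]$.

**Theorem 2.2.** *Let $B_t$ be an analytic family of invariant Hermitian forms on $I_t$. Assume:*

* *(a) for every $t$, all constituents of the radical of $B_t$ have degree $>c$;*
* *(b) $I_0$ is unitarizable, and all its constituents have degree $c$.*

*If $B_{t_0}$ is positive semidefinite for some $t_0\in[0,1]$, then $B_0$ is positive definite.*

By (a) and (b), $B_0$ is nondegenerate. Comparing it with an invariant inner product gives a decomposition into subrepresentations
$$I_0=I^+\oplus I^-,$$
orthogonal for $B_0$, with $\pm B_0$ positive definite on $I^\pm$. We must show that $I^-=0$.

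*Proof for archimedean $k$.* Let $V_{\min}$ be the sum of the lowest $K$-types of $V$. It is finite-dimensional and independent of $t$. By Vogan's theorem [Vo81, §§6.5–6.6], a constituent of $I_t$ contains one of these $K$-types if and only if it is a Langlands subquotient of $I_t$. By the proof of Lemma 2.1, these are exactly the constituents of degree $c$.

So (a) implies that $B_t$ is nondegenerate on $V_{\min}$ for every $t$. It is positive definite there at $t_0$, hence also at $0$. By (b), every constituent of $I^-$ would contain a lowest $K$-type of $V$. Therefore $I^-=0$. ∎

### 2.3. The $p$-adic case

Let $k$ be $p$-adic. Consider all pairs $(C,\xi)$, where $C\subset G$ is a compact open subgroup and $\xi$ is an irreducible smooth representation of $C$. We attach two functions of such pairs to a representation $X$ with an invariant Hermitian form $B$, possibly degenerate:

* $m(X)(C,\xi)$ is the dimension of the $\xi$-isotypic subspace of $X$;
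* $\operatorname{sg}(B)(C,\xi)$ is the number of positive minus the number of negative eigenvalues of $B$ on that subspace.

The map $m$ extends linearly to $R(G)$. By Mackey's formula, $m(i_Q(\tau_\lambda))$ is independent of $\lambda$, because unramified characters are trivial on compact subgroups.

A Hermitian irreducible representation $\rho$ has a nonzero invariant Hermitian form, unique up to a real scalar. Write $\operatorname{sg}(\rho)$ for its signature function, which is defined up to sign.

If $B$ is nondegenerate on $X$, then
$$\operatorname{sg}(B)\ \text{ is an integral combination of the }\operatorname{sg}(\rho),\ \ \rho\text{ a Hermitian constituent of }X.\tag{2.2}$$
To see this, take an irreducible submodule $Y$. Either $B|_Y$ is nondegenerate and $Y$ splits off, or $Y$ is isotropic and $Y^\perp/Y$ has the same signature function as $X$. Now use induction on the length.

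**Lemma 2.3.** *Let $B_t$ be an analytic family of invariant Hermitian forms on $i_Q(\tau_{\nu+t\lambda})$, where $\tau$ is irreducible. Suppose that $B_t$ is nondegenerate for at least one $t$. Then each difference $\operatorname{sg}(B_{t'})-\operatorname{sg}(B_{t''})$ is an integral combination of functions $\operatorname{sg}(\rho)$, where $\rho$ is a Hermitian constituent of the radical of some $B_t$.*

*Proof.* All constituents in the family lie in one Bernstein component. So there is an open subgroup $C_0\subset K$ under which each of them has a nonzero fixed vector. The form $B_t$ is degenerate exactly when its determinant on $V^{C_0}$ vanishes. This happens on a finite set $Z$.

Given $(C,\xi)$, choose an open normal subgroup $C'$ of $C$ contained in $K\cap\ker\xi$. The $\xi$-isotypic projectors form an analytic family of idempotents on the fixed finite-dimensional space $V^{C'}$. Hence the restriction of $B_t$ to the $\xi$-isotypic space is given locally by an analytic Hermitian matrix. In particular, $\operatorname{sg}(B_t)$ is constant on each component of $[0,1]\setminus Z$.

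At $t_1\in Z$ we use the Jantzen filtration [Vo84, §3]. Let $V^j$ consist of the values $f(t_1)$ of analytic germs $f(t)$, with values in a finite-dimensional subspace of $V$, such that $B_t(f(t),f')=O((t-t_1)^j)$ for all $f'\in V$. This is a finite filtration by subrepresentations, with $V^1=\operatorname{rad}B_{t_1}$. The limit of $(t-t_1)^{-j}B_t$ defines a nondegenerate invariant Hermitian form $B^j$ on $V^j/V^{j+1}$.

Near $t_1$, each of the Hermitian matrices above is analytically congruent to a diagonal matrix with entries $\pm(t-t_1)^j$. Thus, for $t\ne t_1$ near $t_1$,
$$\operatorname{sg}(B_t)=\operatorname{sg}(B_{t_1})+\sum_{j\ge1}\operatorname{sign}(t-t_1)^j\operatorname{sg}(B^j).$$
Apply (2.2) to the forms $B^j$ with $j\ge1$. ∎

**Lemma 2.4.** *If $\rho$ is Hermitian and irreducible of degree $d$, then $\operatorname{sg}(\rho)\in m(R_{\ge d})$.*

*Proof.* If $\rho$ is unitary and tempered, then $\operatorname{sg}(\rho)=\pm m(\rho)\in m(R_d)$.

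Up to unramified twist, a Bernstein component of a Levi subgroup contains only finitely many discrete series representations [Wa, VIII.1]. So the degree takes finitely many values on the Bernstein component of $\rho$, and we may argue by descending induction on $d$.

Let $\rho$ be the Langlands quotient of $i_Q(\tau_\lambda)$, with $\lambda\ne0$. Its Hermitian dual has Langlands data $(\bar Q,\tau,-\lambda)$. By uniqueness, there is a Weyl element $w$ with
$$w\bar Qw^{-1}=Q,\qquad w\tau\cong\tau,\qquad w\lambda=-\lambda.$$
Compose $J_{\bar Q|Q}(\tau_{t\lambda})$ with translation by $w$ and a fixed isomorphism $w\tau\cong\tau$. This gives an operator $i_Q(\tau_{t\lambda})\to i_Q(\tau_{-t\lambda})$, and hence an invariant sesquilinear form $A_t$ on $i_Q(\tau_{t\lambda})$.

For $t>0$ the form $A_t$ is analytic in $t$, is nonzero, and factors through the Langlands quotient in both variables. At $t=0$ it has at worst a pole of finite order, by the rationality of intertwining operators [Wa, IV.1]. It is nondegenerate for generic $t$. Indeed, $\lambda$ is regular, so $J_{Q|\bar Q}J_{\bar Q|Q}$ is a nonzero meromorphic scalar function of $t$ [Wa, IV.3].

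Put $A_t^*(f,f')=\overline{A_t(f',f)}$. One of the Hermitian families $A_t+A_t^*$ and $i(A_t-A_t^*)$ is not identically zero. Multiply it by a real rational function of $t$ to obtain a family $B_t$ that is analytic and nonzero at every point of $[0,1]$.

For $t>0$, the form $B_t$ is a nonzero invariant form on the Langlands quotient. Its radical is therefore the maximal proper submodule, whose constituents have degree $>d$. In particular $B_t$ is generically nondegenerate, and $\operatorname{sg}(B_1)=\pm\operatorname{sg}(\rho)$.

At $t=0$, all constituents are unitary and tempered of degree $d$. Their signature functions lie in $m(R_d)$, and so does $\operatorname{sg}(B_0)$, by (2.2). Lemma 2.3 and the induction hypothesis now give $\operatorname{sg}(B_1)\in m(R_{\ge d})$. ∎

The next lemma takes the place of lowest $K$-types.

**Lemma 2.5.** *Let $x\in R(G)$ satisfy $m(x)=0$. Then the virtual dimension $\dim(p_cx)^C$ is zero for every $c$ and every compact open subgroup $C$.*

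*Proof.* Consider the linear form $\ell(y)=\dim(p_cy)^C$ on $R(G)$. It has two properties.

* It is supported on finitely many Bernstein components, because $p_c$ preserves cuspidal support.
* For every $Q$ and every irreducible representation $\rho$ of $M_Q$, the number $\ell(i_Q(\rho\otimes\eta))$ is independent of the unramified character $\eta$. This follows from Lemma 2.1(2) and Mackey's formula.

The trace Paley–Wiener theorem [BDK] says that a linear form which is supported on finitely many components, and is regular in every such family, is a trace. So $\ell(y)=\operatorname{tr}y(h)$ for some $h\in C_c^\infty(G)$.

Let $\gamma$ be a strongly regular semisimple element lying in no compact subgroup. We claim that the orbital integral $O_\gamma(h)$ vanishes. After conjugation, $\gamma$ is elliptic in some Levi subgroup $M_Q$, possibly $G$ itself. An elliptic maximal torus of $M_Q$ meets the common kernel of the unramified characters of $M_Q$ in a compact group. So $\eta(\gamma)\ne1$ for some unramified character $\eta$.

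Let $h^Q$ be the constant term of $h$ along $Q$, so that $\operatorname{tr}\rho(h^Q)=\operatorname{tr}i_Q(\rho)(h)$. By the second property, $(\eta-1)h^Q$ has trace zero in every irreducible representation of $M_Q$. By Kazhdan's density theorem [Ka], its regular orbital integrals vanish. Hence $(\eta(\gamma)-1)O_\gamma(h^Q)=0$. Parabolic descent of orbital integrals gives $O_\gamma(h)=0$, as claimed.

Since $m(x)=0$, the character of $x$ vanishes on every compact open subgroup. Every compact subgroup lies in a compact open one. So at each strongly regular element, either the character of $x$ or the orbital integral of $h$ vanishes. The Weyl integration formula gives $\ell(x)=\operatorname{tr}x(h)=0$. ∎

*Proof of Theorem 2.2 for $p$-adic $k$.* By (a) and Lemmas 2.3 and 2.4,
$$\operatorname{sg}(B_{t_0})\equiv\operatorname{sg}(B_0)=m(I^+)-m(I^-)\pmod{m(R_{>c})}.$$
Since $B_{t_0}$ is positive semidefinite, (a) also gives
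$$\operatorname{sg}(B_{t_0})=m(I_{t_0})-m(\operatorname{rad}B_{t_0})\equiv m(I^+)+m(I^-)\pmod{m(R_{>c})}.$$
Thus $m([I^-]-y)=0$ for some $y\in R_{>c}$. By Lemma 2.5, $\dim(p_c[I^-])^C=0$ for all $C$. By (b) and Lemma 2.1(1), $p_c[I^-]$ is the sum of the standard modules of the constituents of $I^-$. This sum must be empty, so $I^-=0$. ∎

## 3. The local intertwining operators

### 3.1. The groups

Let $G$ be the split group $GSpin_{2n}$ if $r=\wedge^2$, and $GSpin_{2n+1}$ if $r=\mathrm{Sym}^2$ (see [AS]). Its character lattice has basis $e_0,\dots,e_n$. The positive roots are $e_i\pm e_j$ for $1\le i<j\le n$, together with $e_1,\dots,e_n$ in the odd case. The coroots are
$$(e_i-e_j)^\vee=e_i^*-e_j^*,\qquad(e_i+e_j)^\vee=e_i^*+e_j^*-e_0^*,\qquad e_i^\vee=2e_i^*-e_0^*.$$

Let $P$ be the Siegel parabolic subgroup. Its Levi factor $M=GL_n\times GL_1$ has the roots $e_i-e_j$. Put
$$\sigma=\pi\boxtimes\chi^{-1},\qquad\sigma_s=\pi|\det|^{s/2}\boxtimes\chi^{-1},\qquad I(s)=i_P(\sigma_s).$$
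The coroots show that exactly one Langlands–Shahidi $L$-function is attached to these data, namely $\Lambda(s,\pi,r\otimes\chi)$. Write $L_v(s)$ for its factor at $v$.

Fix a place $v$. Since $\pi_v$ is unitary and generic, it is irreducibly induced from
$$\delta_1|\det|^{a_1}\boxtimes\dots\boxtimes\delta_l|\det|^{a_l},\qquad -\tfrac12<a_i<\tfrac12,$$
where the $\delta_i$ are unitary discrete series representations. The multiset $\{(\delta_i,a_i)\}$ is stable under changing the signs of all the $a_i$. Let $\varphi_i$ be the parameter of $\delta_i$. Then
$$L_v(s)=\prod_{i<j}L(s+a_i+a_j,\varphi_i\otimes\varphi_j\otimes\chi_v)\prod_iL(s+2a_i,r(\varphi_i)\otimes\chi_v).\tag{3.1}$$
Local $L$-factors never vanish, and those of tempered parameters are holomorphic in the open right half-plane. So $L_v(s)$ is holomorphic and nonzero for $\operatorname{Re}s\ge1$.

Let $Q\subset P$ be the corresponding parabolic subgroup. Put $\delta=\delta_1\boxtimes\dots\boxtimes\delta_l\boxtimes\chi_v^{-1}$ and $c=b(\delta)$. For $\mu\in\mathbb C^l$, let $\delta_\mu$ be obtained by twisting each $\delta_i$ by $|\det|^{\mu_i}$. Then
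$$I_v(s)=i_Q(\delta_{\nu+s\lambda}),\qquad\nu=(a_1,\dots,a_l),\quad\lambda=(\tfrac12,\dots,\tfrac12).$$

### 3.2. Rank one

Each reduced root $\beta$ of the split centre of $M_Q$ determines a Levi subgroup in which $M_Q$ is maximal. In that group we have the operator $J_\beta(z)$ on the representation induced from $\delta_\mu$. It depends on one linear function $z$ of $\mu$. Its Langlands–Shahidi $L$-factor is $L(z,\varrho_\beta)$, where, for positive $\beta$:

| type of $\beta$ | $z$ | $\varrho_\beta$ |
|---|---|---|
| difference of blocks $i<j$ | $\mu_i-\mu_j$ | $\varphi_i\otimes\varphi_j^\vee$ |
| sum of blocks $i<j$ | $\mu_i+\mu_j$ | $\varphi_i\otimes\varphi_j\otimes\chi_v$ |
| single block $i$ | $2\mu_i$ | $r(\varphi_i)\otimes\chi_v$ |

The last root is absent if $r(\varphi_i)=0$. For $-\beta$, replace $(z,\varrho_\beta)$ by $(-z,\varrho_\beta^\vee)$. Each $\varrho_\beta$ is tempered.

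We use three known facts. Here $\doteq$ means equality up to an entire function without zeros.

**(L1)** The Jacquet integrals on the source and target of $J_\beta(z)$ are entire, nowhere zero families of Whittaker functionals $\Omega(z)$ and $\Omega'(z)$. By [Sh85] and [Sh90, Theorem 3.5], they satisfy
$$\Omega(z)\doteq\frac{L(1-z,\varrho_\beta^\vee)}{L(z,\varrho_\beta)}\,\Omega'(z)\circ J_\beta(z).$$

**(L2)** By [Sh90, Corollary 3.6],
$$J_{-\beta}(-z)J_\beta(z)\doteq\frac{L(z,\varrho_\beta)\,L(-z,\varrho_\beta^\vee)}{L(1+z,\varrho_\beta)\,L(1-z,\varrho_\beta^\vee)}.$$

**(L3)** A standard module whose Langlands quotient is generic is irreducible [Vo78, HM, HO].

Put
$$\mathcal N_\beta(z)=\frac{L(1+z,\varrho_\beta)}{L(z,\varrho_\beta)}J_\beta(z).$$

**Lemma 3.1.** *For $\operatorname{Re}z>-1$, the operator $\mathcal N_\beta(z)$ is holomorphic, and all constituents of its kernel have degree $>c$. It is bijective for $|\operatorname{Re}z|<1$.*

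*Proof.* Suppose $\operatorname{Re}z>0$. The source is a standard module of degree $c$, and the normalizing factor is holomorphic and nonzero. This gives holomorphy and the assertion about the kernel. If also $\operatorname{Re}z<1$, the scalar in (L1) is finite, so the image of $J_\beta(z)$ is generic. By (L3) the operator is injective. It is then bijective, since its source and target have the same composition factors.

By (L2), $\mathcal N_{-\beta}(-z)\mathcal N_\beta(z)=u(z)$ with $u$ entire and nowhere zero. The case $-1<\operatorname{Re}z<0$ therefore follows from the previous case applied to $-\beta$.

If $\operatorname{Re}z=0$, then $\mathcal N_{-\beta}(-z)$ is the adjoint of $\mathcal N_\beta(z)$. So, away from possible poles, $\|\mathcal N_\beta(z)f\|^2=u(z)\|f\|^2$. This excludes poles on the imaginary axis and proves bijectivity there. ∎

### 3.3. The Siegel operator

Put
$$\mathcal N_v(s)=\frac{L_v(s+1)}{L_v(s)}J_{\bar P|P}(\sigma_{v,s}).$$

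**Proposition 3.2.**

1. *At every $s$ with $\operatorname{Re}s\ge0$, the operator $\mathcal N_v(s)$ is holomorphic and nonzero, and all constituents of its kernel have degree $>c$.*
2. *$I_v(0)$ is unitarizable, and all its constituents have degree $c$.*

*Proof.* The operator $J_{\bar P|P}$ is a product of operators induced from the $J_\beta$, one for each reduced root in the unipotent radical of $P$. These roots form the last two rows of the table. By (3.1), $\mathcal N_v(s)$ is the corresponding product of operators induced from the $\mathcal N_\beta(z)$, with $z=s+a_i+a_j$ and $i\le j$. In each case $\operatorname{Re}z>-1$.

By Lemmas 3.1 and 2.1, each factor is holomorphic and its kernel has only constituents of degree $>c$. Every constituent of the kernel of a product is a constituent of the kernel of some factor. So the same holds for $\mathcal N_v(s)$. Since $[I_v(s)]$ is a nonzero element of $R_c$, the kernel is a proper submodule. This proves part 1.

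The representation $I_v(0)$ is unitarily induced from $\sigma_v$. As in the proof of Lemma 2.1, its class is that of a direct sum of standard modules of degree $c$, obtained by choosing a parabolic for which $\nu$ is dominant. The Langlands intertwining operator on this direct sum is a product of operators induced from the $J_\beta(z)$, with $z$ positive and of the form $\pm a_i\pm a_j$. Thus $0<z<1$, and the operator is injective by Lemma 3.1. So these standard modules are irreducible. ∎

## 4. Proof of Theorem 1.1

Twisting $\pi$ or $\chi$ by $|\cdot|^{it}$ only translates $s$. We may therefore assume that $\chi$ and the central character of $\pi$ are trivial on $\mathbb R_{>0}$, embedded diagonally at the archimedean places. Then $\pi^\vee\cong\pi\otimes\chi|\cdot|^{it}$ forces $t=0$. Write $\Lambda_r(s)=\Lambda(s,\pi,r\otimes\chi)$.

### 4.1. Eisenstein series

Let $E(f,s)$ be the Eisenstein series attached to $I(s)$. Let $\mathcal M(s)$ be the global intertwining operator for the Weyl element $w$ of minimal length that carries $\bar P$ to a standard parabolic. If $P$ is self-associate, then $we_i^*=e_0^*-e_{n+1-i}^*$ for $i\ge1$, and so
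$$w\sigma\cong(\pi^\vee\otimes\chi^{-1})\boxtimes\chi^{-1}.$$

Let $S$ be a sufficiently large finite set of places, containing the archimedean, dyadic and ramified ones. Let $V_S=\bigotimes_{v\in S}V_v$ be the space of $K$-finite vectors of $I(s)$ that are spherical outside $S$. We realize it independently of $s$, with the inner product of $I(0)$.

We use the following standard facts. For (E1) and (E2) see [MW, IV.1 and IV.3]. For (E3) see [Sh10, Chapters 3 and 7].

**(E1)** $\mathcal M(s)$ is holomorphic on $\operatorname{Re}s=0$. Its poles in $\operatorname{Re}s>0$ are real and simple. They can occur only if $P$ is self-associate and $w\sigma\cong\sigma$.

**(E2)** In that case $\mathcal M(s)$ acts on $V_S$ and is self-adjoint for real $s$. Its residue at a pole $s_0>0$ is positive semidefinite, since it computes the inner product of the residual Eisenstein series. Moreover $E(f,s)=E(\mathcal M(s)f,-s)$.

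**(E3)** For $f\in V_S$, the Whittaker coefficient of $E(f,s)$ at the identity is
$$L^S(1+s,\pi,r\otimes\chi)^{-1}\,\mathcal W(s)f.$$
Here $\mathcal W(s)$ is the product of the Jacquet integrals at the places in $S$. It is entire, and it is a nonzero functional for every $s$.

By the Gindikin–Karpelevich formula, on $V_S$ we have
$$\mathcal M(s)=\frac{\Lambda_r(s)}{\Lambda_r(s+1)}\,\mathcal N(s),\qquad\mathcal N(s)=\bigotimes_{v\in S}\mathcal N_v(s).\tag{4.1}$$
Here we have absorbed translation by $w$ into $\mathcal N_v(s)$. In the situation of (E2) we also absorb the local components of the identification $w\sigma\cong\sigma$, so that $\mathcal N_v(s)$ maps $I_v(s)$ to $I_v(-s)$. These isomorphisms do not depend on $s$.

By Proposition 3.2, $\mathcal N(s)$ is holomorphic and nonzero for $\operatorname{Re}s\ge0$. Therefore
$$\mathcal M(s)\ \text{ and }\ \frac{\Lambda_r(s)}{\Lambda_r(s+1)}\ \text{ have the same poles, with the same orders, in }\operatorname{Re}s\ge0.\tag{4.2}$$

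The function $\Lambda_r$ is holomorphic for large $\operatorname{Re}s$. Suppose that $\pi^\vee\not\cong\pi\otimes\chi$. Moving left in steps of $1$, we see from (E1) and (4.2) that $\Lambda_r$ is holomorphic for $\operatorname{Re}s\ge0$. The same applies to $(\pi^\vee,\chi^{-1})$, so (1.1) shows that $\Lambda_r$ is entire. This proves part 1.

### 4.2. The essentially self-dual case

From now on assume $\pi^\vee\cong\pi\otimes\chi$. Then each $r(\phi_v)\otimes\chi_v$ is self-dual, and (1.1) becomes
$$\Lambda_r(s)=\varepsilon_r\,q_r^{1/2-s}\Lambda_r(1-s).\tag{4.3}$$
Applying this twice gives $\varepsilon_r=\pm1$. The argument just given for part 1 shows that all poles of $\Lambda_r$ are real. Also,
$$\Lambda_{\wedge^2}(s)\,\Lambda_{\mathrm{Sym}^2}(s)=\Lambda(s,\pi\times\pi^\vee).\tag{4.4}$$

The right side of (4.4) is holomorphic and nonzero for $\operatorname{Re}s>1$, and has a simple pole at $s=1$ [JS]. Its root number is $1$, because
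$$\varepsilon(\tfrac12,\pi_v\times\pi_v^\vee,\psi_v)=\omega_{\pi_v}(-1)^{n-1}$$
at every place, where $\omega_{\pi_v}$ is the central character. This identity is the theorem of [BH] at finite places and a direct computation at infinite places; see also [La]. Hence
$$\varepsilon_{\wedge^2}\,\varepsilon_{\mathrm{Sym}^2}=1.\tag{4.5}$$

**Lemma 4.1.** *$\Lambda_r$ is real on the real axis, and it is holomorphic and positive on $(1,\infty)$.*

*Proof.* Since $\pi_v$ and $\chi_v$ are unitary,
$$\overline{L_v(\bar s)}=L\big(s,(r(\phi_v)\otimes\chi_v)^\vee\big)=L_v(s).$$
This proves the first assertion. It also shows that the shifts in the archimedean Gamma factors are real or occur in conjugate pairs. The product of the nonarchimedean factors tends to $1$ as $s\to+\infty$. So $\Lambda_r(s)>0$ for large real $s$.

The partial functions $L^S(s,\pi,r\otimes\chi)$ are holomorphic for $s>1$, by [Be] and [Ta]. This is our only use of those results. By (3.1), both complete functions are then holomorphic for $s>1$. By (4.4) neither vanishes there, so both are positive. ∎

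**Proposition 4.2.** *Every pole $s_0\in(0,1]$ of $\Lambda_r$ is simple, and*
$$\varepsilon_r\operatorname*{Res}_{s=s_0}\Lambda_r(s)>0.$$

*Proof.* By Lemma 4.1 and (4.2), $\mathcal M(s)$ has a pole of the same order at $s_0$. By (E1) the pole is simple, and we are in the situation of (E2). Put
$$\kappa=\frac{\operatorname{Res}_{s=s_0}\Lambda_r(s)}{\Lambda_r(s_0+1)}.$$
This is a nonzero real number with the same sign as the residue. By (E2) and (4.1), $\kappa\,\mathcal N(s_0)$ is positive semidefinite.

*Step 1: local Hermitian forms.* By (E2), (4.1) and Lemma 4.1, $\mathcal N(s)$ is self-adjoint for all but finitely many $s\in[0,1]$. By continuity it is self-adjoint for all of them. Its tensor factors are nonzero, so
$$\mathcal N_v(s)^*=c_v(s)\,\mathcal N_v(s),\qquad|c_v(s)|=1,\qquad\prod_{v\in S}c_v(s)=1.$$
Each $c_v$ is real analytic on $[0,1]$, since it is locally a quotient of matrix coefficients with nonzero denominator. Choose analytic square roots $u_v$ of the $c_v$. Their product is a constant $\pm1$, and after changing one sign we may assume it is $1$.

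The operator $u_v(s)\mathcal N_v(s)$ is self-adjoint. So
$$B_{v,s}(f,f')=\langle u_v(s)\mathcal N_v(s)f,f'\rangle$$
is an analytic family of invariant Hermitian forms on $I_v(s)$, with radical $\ker\mathcal N_v(s)$. The tensor product of these forms is $\langle\mathcal N(s)\,\cdot\,,\cdot\,\rangle$.

*Step 2: passing from $s_0$ to $0$.* A tensor product of nonzero Hermitian forms is semidefinite only if every factor is. So there are signs $\theta_v$ such that $\theta_vB_{v,s_0}$ is positive semidefinite, and $\prod_v\theta_v=\operatorname{sign}\kappa$.

By Proposition 3.2, each family $\theta_vB_{v,s}$ satisfies the hypotheses of Theorem 2.2. Hence $\theta_vB_{v,0}$ is positive definite for every $v\in S$. It follows that
$$\kappa\,\mathcal N(0)\ \text{ is positive definite.}\tag{4.6}$$

*Step 3: an eigenvalue of $\mathcal N(0)$.* Take Whittaker coefficients in the identity $E(f,s)=E(\mathcal M(s)f,-s)$. Using (E3), (4.1) and (4.3), we obtain
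$$\mathcal W(s)=\varepsilon_r\,q_r^{1/2-s}\left(\prod_{v\in S}\frac{L_v(1-s)}{L_v(1+s)}\right)\mathcal W(-s)\circ\mathcal N(s).$$
Each $L_v(1)$ is finite and nonzero. Setting $s=0$ gives
$$\mathcal W(0)=\varepsilon_r\,q_r^{1/2}\,\mathcal W(0)\circ\mathcal N(0).$$
The functional $\mathcal W(0)$ is nonzero on some $K$-isotypic subspace of $V_S$. That subspace is finite-dimensional and stable under $\mathcal N(0)$. So $\varepsilon_rq_r^{-1/2}$ is an eigenvalue of $\mathcal N(0)$. By (4.6), $\kappa\varepsilon_r>0$. ∎

### 4.3. End of the proof

By (4.4), at least one of the two functions has a pole at $s=1$. They cannot both have one, since their product has a simple pole.

Let $\Lambda_{r_0}$ be the one with the pole. By Proposition 4.2 the pole is simple. Its residue is positive, because $\Lambda_{r_0}>0$ on $(1,\infty)$. Proposition 4.2 therefore gives $\varepsilon_{r_0}=1$. By (4.5), both root numbers equal $1$. This proves part 3.

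Now let $r$ be either representation, and suppose that $\Lambda_r$ has a pole at $s_0\in(0,1)$. By (4.3) it also has a pole at $1-s_0\in(0,1)$. By Proposition 4.2, both poles are simple and have positive residue. But (4.3), with $\varepsilon_r=1$, gives
$$\operatorname*{Res}_{s=s_0}\Lambda_r(s)=-\,q_r^{1/2-s_0}\operatorname*{Res}_{s=1-s_0}\Lambda_r(s).$$
This is a contradiction, including when $s_0=\frac12$.

We have seen that there are no non-real poles. There are none in $(1,\infty)$ by Lemma 4.1, and hence none in $(-\infty,0)$ by (4.3). Finally, (4.3) shows that $\Lambda_r$ has the same order at $0$ as at $1$. This proves part 2. ∎

**Corollary 4.3.** *Let $\pi$ and $\chi$ be normalized as at the start of Section 4, with no self-duality assumption. The Siegel Eisenstein series $E(f,s)$ on $GSpin_{2n}$ or $GSpin_{2n+1}$ is holomorphic for $\operatorname{Re}s\ge0$, except for at most a simple pole at $s=1$. This pole occurs for some $f$ if and only if $\Lambda(s,\pi,r\otimes\chi)$ has a pole at $s=1$.*

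*Proof.* The poles of $E$ in this region are those of $\mathcal M(s)$ [MW, IV.1]. By (E1) they are real and positive, and they require $\pi^\vee\cong\pi\otimes\chi$. Now apply (4.2), Lemma 4.1 and Theorem 1.1. ∎
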